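\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bbR{\mathbb R}
\newcommand\bbZ{\mathbb Z}
\newcommand\E{\operatorname{\mathbb E{}}}
\renewcommand\P{\operatorname{\mathbb P{}}}
\renewcommand\L{\operatorname{L}}
\newcommand\hP{\widehat{\mathbb P}}
\newcommand\Pto{\overset{\mathrm{P}}{\longrightarrow}}
\newcommand\eps{\varepsilon}

\title{The Number of Pareto Record Frontiers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
From $n$ i.i.d.\ $d$-dimensional observations with independent continuous coordinates, remove the current Pareto records, and repeat until nothing is left. The number of frontiers uncovered in this way is the length of a longest chain. It is asymptotic to $c_d n^{1/d}$, where $c_d$ is the $d$-dimensional Ulam--Hammersley constant. Bollob\'as and Winkler showed in 1988 that $0 \leq e - c_d = O(d^{-1} \ln d)$. We prove that
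\[
c_d = e - \frac{2 \pi^2 e}{d^2\,(\ln d + 3 \ln \ln d + O(1))^2} \quad \mbox{as $d \to \infty$}.
\]

We also show that this correction is universal. For the order induced by any proper convex cone in $\bbR^d$, and in any interior direction, the growth rate of the longest chain falls short of its first-moment bound by the same relative amount, to the stated precision. The light cone gives the corresponding expansion for the proper-time constant of random causal sets in Minkowski space. For the coordinatewise order the expansion remains valid when $d$ grows with $n$, provided that $d \ln d \leq (\ln n)/15$.
\end{abstract}

\maketitle

\section{Introduction, background, and main results}\label{S:intro}

Fill and Naiman~\cite{FN} located the frontier formed by the current Pareto records of a multivariate sample and found the order of its width. That frontier and the records on it are by now understood in fine detail; see~\cite{FNS, Fill} for fixed dimension and~\cite{BIJM} for growing dimension. Behind it lies a second frontier, behind that a third, and so on. The number of these frontiers and the positions of the deep ones are governed by one constant $c_d$, whose value is unknown for every $d \geq 3$. This paper determines how $c_d$ approaches its limit as the dimension increases.

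{\bf Notation:\ }As in~\cite{FN}, $\L$ stands for $\ln$ and $\L_2$ for $\ln \ln$, and $x_+ := x_1 + \dots + x_d$. The volume of a set $B$ is $|B|$, and $a \wedge b := \min\{a, b\}$. The letters $C, C_0, C_1$ denote absolute constants, and $C$ may change from line to line. Except in Proposition~\ref{P:flat}, the constants implied by $O(\cdot)$ and $\Omega(\cdot)$ are also absolute.

\subsection{Pareto layers and their frontiers}\label{S:layers}

Let $d \geq 2$, and let $X^{(1)}, X^{(2)}, \dots$ be i.i.d.\ vectors in $\bbR^d$ with independent Exponential$(1)$ coordinates. Write $x \prec y$ if every coordinate of $y - x$ is positive. A \emph{chain} is a set totally ordered by $\prec$, and its \emph{length} is its cardinality.

\begin{definition}
(a)~The first \emph{layer} at time $n$ consists of the current records, that is, the maximal elements of $\{X^{(1)}, \dots, X^{(n)}\}$. The $k$th layer consists of the maximal elements of what remains after the first $k - 1$ layers are removed. We write $H_n$ for the number of nonempty layers.

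(b)~The \emph{$k$th frontier} $F_{n,k}$ is the boundary, relative to $[0, \infty)^d$, of the set of $x \in [0, \infty)^d$ such that no member $y$ of the $k$th layer satisfies $x \prec y$.
\end{definition}

Thus $F_{n,1}$ is the frontier of~\cite{FN}. Let $D_n(x)$ be the length of a longest chain among those of the first $n$ observations that are $\succ x$. An observation $y$ is in layer $D_n(y) + 1$. Hence $H_n$ is the length of a longest chain in the sample, and $F_{n,k}$ is the relative boundary of $\{D_n < k\}$. The law of $H_n$ is the same for all continuous marginal distributions.

We use two known facts. First, Bollob\'as and Winkler~\cite{BW} proved that
\begin{equation}\label{cd}
H_n / n^{1/d} \Pto c_d
\end{equation}
for a positive constant $c_d$. Second, the length $H$ of a longest chain formed inside a given set by finitely many independent points is a configuration function in the sense of Boucheron, Lugosi, and Massart~\cite{BLM}, whatever the partial order. Their theorem gives, for $t > 0$,
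\begin{equation}\label{conc}
\P(H \geq \E H + t) \leq e^{- t^2 / (2 \E H + 2t/3)}, \qquad
\P(H \leq \E H - t) \leq e^{- t^2 / (2 \E H)}.
\end{equation}
By binomial approximation, \eqref{conc} also holds for a Poisson process of finite total intensity. One consequence of~\eqref{cd}--\eqref{conc} is that $\E H_n \sim c_d n^{1/d}$.

\subsection{The constant $c_d$}\label{S:cd}

The coordinate sum varies over $F_{n,1}$ by about $(d - 1) \L_2 n$; see~\cite{FN}. The following simple result shows that deep frontiers are flat and that $c_d$ fixes their position. For $k$ of order $n^{1/d}$, compare Calder et al.~\cite{CEH}.

\begin{proposition}\label{P:flat}
Fix $d$, and let $k = k_n$ satisfy $k / \L_2 n \to \infty$ and $k = o(n^{1/d})$. Then
\[
\sup_{x \in F_{n,k}} \big| x_+ - (\L n - d \L k + d \L c_d) \big| \Pto 0.
\]
\end{proposition}

\begin{proof}
Let $b := \L n - d \L k + d \L c_d$, which tends to infinity, and fix $\eta > 0$. For $y \in [0, \infty)^d$, the observations $\succ y$ are translates by $y$ of a sample of the original kind whose size is Binomial$(n, e^{-y_+})$. Hence $\E D_n(y) \sim k\,e^{(b - y_+)/d}$ uniformly for $|y_+ - b| \leq 2 \eta$.

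The grid $(\eta / d) \bbZ^d$ has $O((\L n)^d)$ nonnegative points $y$ with $\eta \leq |y_+ - b| \leq 2 \eta$. By~\eqref{conc}, outside an event of probability $O((\L n)^d) e^{- \Omega(k)} = o(1)$, we have $D_n(y) < k$ at all those with $y_+ > b$ and $D_n(y) \geq k$ at all those with $y_+ < b$. Since $D_n$ is nonincreasing in each coordinate, it follows that $D_n(x) < k$ whenever $x_+ \geq b + 2 \eta$ and $D_n(x) \geq k$ whenever $x_+ \leq b - 2 \eta$.
\end{proof}

For $d = 2$, finding $c_d$ is Ulam's problem on increasing subsequences. Hammersley~\cite{Ham} proved that the limit exists, and $c_2 = 2$ by the work of Logan and Shepp~\cite{LS} and Vershik and Kerov~\cite{VK}. The problem in general dimension goes back to Steele~\cite{Steele} and Winkler~\cite{Winkler}. Bollob\'as and Winkler~\cite{BW} showed that
\begin{equation}\label{BWbounds}
e \left[ 1 - (1 + o(1)) \frac{\L d}{2 d} \right] = \frac{d^2}{(d!)^{1/d}\,\Gamma(1/d)} \leq c_d \leq e.
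\end{equation}
The lower bound comes from a greedy construction and the upper bound from the expected number of chains. Pittel~\cite{Pittel} has recently given a sharper upper bound. To our knowledge, the order of magnitude of $e - c_d$ has not previously been determined.

\subsection{Main results}\label{S:main}

For $d \geq 3$ put
\[
\Delta_d := \frac{2 \pi^2}{d^2 (\L d + 3 \L_2 d)^2}, \qquad \rho_d := \frac{1}{d^2 (\L d)^3}.
\]
An error $O(\rho_d)$ in $\Delta_d$ amounts to an error $O(1)$ in $\L d + 3 \L_2 d$.

\begin{theorem}\label{T:main}
\

{\rm (a)~\underline{The constant $c_d$}:} As $d \to \infty$,
\[
c_d = e\,[1 - \Delta_d + O(\rho_d)].
\]
In particular, $e - c_d \sim 2 \pi^2 e / (d \L d)^2$.
\smallskip

{\rm (b)~\underline{Growing dimension}:} If $d = d_n \to \infty$ and $n \geq d^{15 d}$, then with probability tending to~$1$ we have
\[
H_n = e\,n^{1/d}\,[1 - \Delta_d + O(\rho_d)].
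\]
\end{theorem}

Part~(a) is a special case of a theorem about arbitrary ordering cones.

\begin{definition}\label{D:cone}
(a)~A \emph{proper cone} is a nonempty open convex cone $K \subset \bbR^d$ whose closure contains no line. Given $K$, we write $x \prec y$ if $y - x \in K$. For $x \in K$, the \emph{interval} $(0, x)$ is $K \cap (x - K)$.

(b)~Let $\Theta$ be the set of linear functionals that are positive on $\overline K \setminus \{0\}$. For $\theta \in \Theta$ and $t > 0$, the \emph{cap} $K_\theta(t)$ is $\{y \in K: \theta(y) < t\}$. For $x \in K$ we set
\[
v(x) := \inf_{\theta \in \Theta} |K_\theta(\theta(x))|.
\]
This is the least volume that a hyperplane through $x$ can cut from $K$.

(c)~For a bounded Borel set $B$, let $H(B)$ be the length of a longest chain among the points in $B$ of a unit-rate Poisson process. Define
\[
\gamma(x) := \lim_{t \to \infty} \frac{H((0, t x))}{t}, \qquad
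\gamma^*(\theta) := \lim_{t \to \infty} \frac{H(K_\theta(t))}{t}.
\]
These limits exist in $L^2$ and are constants (Lemma~\ref{L:dual}).
\end{definition}

\begin{theorem}\label{T:cone}
As $d \to \infty$, the following hold uniformly over all proper cones $K \subset \bbR^d$, all $\theta \in \Theta$, and all $x \in K$.
\smallskip

{\rm (a)~\underline{Longest chain in a cap}:}
\[
\gamma^*(\theta) = \frac{e}{d} \big( d!\,|K_\theta(1)| \big)^{1/d}\,[1 - \Delta_d + O(\rho_d)].
\]

{\rm (b)~\underline{Longest chain in an interval}:}
\[
\gamma(x) = \frac{e}{d} \big( d!\,v(x) \big)^{1/d}\,[1 - \Delta_d + O(\rho_d)].
\]
\end{theorem}

For $K = (0, \infty)^d$ and $x = (1, \dots, 1)$ we have $\gamma(x) = c_d$. Also $v(x) = \inf_\theta \theta_+^d / (d!\,\theta_1 \cdots \theta_d) = d^d / d!$, by the inequality of arithmetic and geometric means. So Theorem~\ref{T:cone}(b) contains Theorem~\ref{T:main}(a).

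Another classical case is the light cone $K = \{(t, u) \in \bbR \times \bbR^{d-1}: t > \|u\|_2\}$. There $m_d := \gamma(x) / |(0, x)|^{1/d}$ does not depend on $x$. This constant converts chain length into proper time in a random causal set. Bollob\'as and Brightwell~\cite{BBbox} and Brightwell and Gregory~\cite{BG} give the bounds
\[
\frac{2^{1 - 1/d}}{\Gamma(1 + 1/d)} \leq m_d \leq \frac{2^{1 - 1/d}\,e\,(d!)^{1/d}}{d}.
\]

\begin{corollary}\label{C:main}
\

{\rm (a)~\underline{Minkowski space}:} As $d \to \infty$,
\[
m_d = \frac{2^{1 - 1/d}\,e\,(d!)^{1/d}}{d}\,[1 - \Delta_d + O(\rho_d)].
\]

{\rm (b)~\underline{Comparison of dimensions}:} There is a constant $C$ such that $c_{d'} > c_d$ whenever $d \geq C$ and $d' \geq (1 + C / \L d)\,d$.
\end{corollary}

\begin{proof}
(a)~Take $x = (1, 0)$ and $\theta(t, u) = t + \langle b, u \rangle$ with $\|b\|_2 < 1$. By Lorentz invariance, $|K_\theta(1)|$ is proportional to $(1 - \|b\|_2^2)^{-d/2}$, so $v(x)$ is attained at $b = 0$. The interval $(0, x)$ consists of two half-size copies of that cap, whence $|(0, x)| = 2^{1 - d} v(x)$.

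(b)~We have $e - c_d = e \Delta_d [1 + O(1 / \L d)]$, and $d^2 \Delta_d$ is decreasing.
\end{proof}

\begin{remark}
(a)~Our results are asymptotic in $d$. They do not evaluate any individual $c_d$, nor do they decide whether $c_{d+1} > c_d$ for every $d$.

(b)~For growing $d$, Bollob\'as and Brightwell~\cite{BBhigh} describe $H_n$ over the whole range of dimensions. Theorem~\ref{T:main}(b) covers a smaller range, with finer precision.

(c)~Corrections of the form $\pi^2 / (\L N)^2$ were found by Brunet and Derrida~\cite{BD} for fronts with a cutoff, and proved by B\'erard and Gou\'er\'e~\cite{BeG} for branching random walks restricted to $N$ particles. The nearest precedent we know for random orders is the theorem of Mallein and Ramassamy~\cite{MR} on longest paths in sparse Barak--Erd\H{o}s graphs. Our model has no population parameter $N$. The main point is that the geometry of $\bbR^d$ supplies one, with $\L N \sim \frac12 d \L d$ for every cone.
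\end{remark}

\subsection{Outline of paper}\label{S:outline}

Here is the heuristic behind the proofs. Expected numbers of chains can be written in terms of a centered random walk $V$ with variance $d$ per step. A rise of $V$ by $\ell$ in $m$ steps corresponds to about $e^{\ell}$ chains, but these chains have only about $m^{d/2}$ points at which to end. Rises larger than $\frac d2 \L m$ are therefore wasted, and $V$ is in effect confined to a strip of that width. Confinement to a strip of width $\ell$ costs $\pi^2 d / (2 \ell^2)$ per step in the exponent. The relevant $m$ is the time between visits of the confined walk to within $O(d)$ of the edges. This time has order $\ell^3 / d^2$, that is, $d (\L d)^3$, and the resulting cost is $d \Delta_d$.

Section~\ref{S:walk} introduces the walk and proves two geometric lemmas that make the count $m^{d/2}$ precise. Section~\ref{S:upper} proves the upper bound in Theorem~\ref{T:cone}, and Section~\ref{S:lower} proves the lower bound. Section~\ref{S:growing} treats growing dimension.

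Two of our devices have well-known ancestors. Counting endpoints instead of paths, as in Section~\ref{S:upper}, is the idea behind tree approximations for directed polymers~\cite{CoD, CV}. Section~\ref{S:lower} combines the second-moment method for oriented percolation~\cite{CD} with the confinement to a strip used for killed branching random walks~\cite{GHS}.

\section{Chains and a random walk}\label{S:walk}

From now on $K$ is any proper cone in $\bbR^d$. We use the multivariate Mecke formula \cite[Thm.~4.4]{LP} throughout: for a Poisson process of rate $\lambda$, the expected sum of a function $f \geq 0$ over $m$-tuples of distinct points is $\lambda^m \int f$.

\subsection{Caps and intervals}

\begin{lemma}\label{L:dual}
The limits in Definition~\ref{D:cone}(c) exist in $L^2$ and are finite. They equal $\sup_t \E H((0, tx)) / t$ and $\sup_t \E H(K_\theta(t)) / t$, respectively. Moreover,
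\begin{equation}\label{dual}
\gamma(x) = \inf_{\theta \in \Theta} \gamma^*(\theta)\,\theta(x).
\end{equation}
\end{lemma}

\begin{proof}
The expected number of chains of length $j$ in $K_\theta(t)$ equals $(d!\,|K_\theta(1)|)^j\,t^{dj} / (dj)!$. Thus $\E H(K_\theta(t))$ grows at most linearly in $t$. So does $\E H((0, tx))$, because $(0, x) \subset K_\theta(\theta(x))$.

Concatenation of chains shows that $x \mapsto \E H((0, x))$ is superadditive on $K$. The function $t \mapsto \E H(K_\theta(t))$ is also superadditive. Indeed, given a longest chain in $K_\theta(s)$, choose $y \in K$ above it with $\theta(y) = s$, and continue the chain in $y + K_\theta(t)$, which is disjoint from $K_\theta(s)$. Fekete's lemma and~\eqref{conc} now give the first two assertions. They also show that $\gamma$ is concave and positively homogeneous, and that $\gamma(x) \leq \gamma^*(\theta) \theta(x)$.

Let $\eta > 0$. By compactness, the closure of $K_\theta(1)$ is covered by finitely many sets $y - K$ with $y \in K$ and $\theta(y) = 1 + \eta$. Every chain in $K_\theta(t)$ lies in one of the corresponding intervals $(0, ty)$. Letting $t \to \infty$ and then $\eta \to 0$ gives
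\[
\gamma^*(\theta) \leq \sup\{\gamma(y): y \in K,\ \theta(y) = 1\}.
\]
By concavity and homogeneity there is a linear functional $\theta_0$ with $\theta_0 \geq \gamma$ on $K$ and $\theta_0(x) = \gamma(x)$. For any $\theta_1 \in \Theta$, the functional $\theta := \theta_0 + \eta \theta_1$ belongs to $\Theta$, and $\gamma^*(\theta) \leq 1$ by the last display. Since $\theta(x) \to \gamma(x)$ as $\eta \to 0$, we obtain~\eqref{dual}.
\end{proof}

By~\eqref{dual}, part~(b) of Theorem~\ref{T:cone} follows from part~(a).

\subsection{The random walk}\label{S:rw}

Fix $\theta \in \Theta$. Theorem~\ref{T:cone}(a) is unaffected by rescaling $\theta$, so we assume that $d!\,|K_\theta(1)| = 1$. Writing $c := d\,\gamma^*(\theta)$, we must prove that
\begin{equation}\label{goal}
c = e\,[1 - \Delta_d + O(\rho_d)].
\end{equation}
All estimates below are for $d$ larger than an absolute constant.

With this normalization,
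\[
p(x) := e^{- \theta(x)}\,{\bf 1}(x \in K)
\]
is a log-concave probability density with supremum~$1$. Let $(S_m)_{m \geq 0}$ be the random walk from $0$ with step density $p$, let $p_m$ be the density of $S_m$, and put
\[
V_m := \theta(S_m) - d m.
\]
Since $|K_\theta(t)| = t^d / d!$, the variable $\theta(S_1)$ has the Gamma$(d, 1)$ distribution. In particular, the law of $V$ does not depend on the cone.

For a number $\eps \in (0, 1)$ to be chosen, let $\Pi$ be a Poisson process of rate
\[
\lambda := e^{- d + \eps},
\]
and let $H_\lambda(B)$ be the length of a longest chain in $\Pi \cap B$. By scaling and Lemma~\ref{L:dual},
\begin{equation}\label{scaling}
\E H_\lambda(K_\theta(d t)) \leq c\,e^{-1 + \eps/d}\,t
\quad \mbox{and} \quad
\frac{H_\lambda(K_\theta(d t))}{t} \Pto c\,e^{-1 + \eps/d}
\end{equation}
as $t \to \infty$. For $f \geq 0$ the Mecke formula gives
\begin{equation}\label{many}
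\E \sum_{\substack{x^1, \dots, x^m \in \Pi \\ 0 \prec x^1 \prec \dots \prec x^m}} f(x^1, \dots, x^m)
= \E \big[ e^{V_m + \eps m} f(S_1, \dots, S_m) \big].
\end{equation}

\subsection{Two geometric lemmas}

The first lemma says that $S_m$ is spread over a volume of at least about $m^{d/2}$. It matters that the bound is exponentially small already for $m = 2$.

\begin{lemma}\label{L:spread}
For every $m \geq 2$,
\[
e^d\,\|p_m\|_2^2 \leq \left( \frac{8}{5 m} \right)^{d/2}.
\]
\end{lemma}

\begin{proof}
Let $\hat f(\xi) := \int e^{- 2 \pi i \langle x, \xi \rangle} f(x)\,dx$. For conjugate exponents $1 < r \leq 2 \leq r'$, the Babenko--Beckner inequality~\cite{Beckner} states that
\[
\|\hat f\|_{r'} \leq \big( r^{1/r} / (r')^{1/r'} \big)^{d/2}\,\|f\|_r.
\]
Take $r' = 2m$ and $r = 2m / (2m - 1)$, and note that $\|p\|_r = r^{- d / r}$. By Plancherel's theorem,
\[
\|p_m\|_2^2 = \|\hat p\|_{2m}^{2m}
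\leq \left[ \frac{1}{2m} \Big( 1 + \frac{1}{2m - 1} \Big)^{- (2m - 1)} \right]^{d/2}
\leq \left( \frac{27}{128\,m} \right)^{d/2}.
\]
Finally, $27 e^2 / 128 < 8/5$.
\end{proof}

The second lemma goes in the opposite direction. It uses the resolution of Bourgain's slicing problem by Klartag and Lehec~\cite{KL}, in its equivalent form for densities (see \cite[Chap.~2]{BGVV}): every log-concave probability density $f$ on $\bbR^d$, with covariance matrix $\Sigma$, satisfies
\begin{equation}\label{slicing}
(\sup f)\,(\det \Sigma)^{1/2} \leq C^d.
\end{equation}
For the orthant and $f = p$ the left side equals~$1$, so Theorem~\ref{T:main} does not depend on~\cite{KL}.

\begin{lemma}\label{L:cover}
There is a constant $C_1$ such that, for every $M \geq C_1 d$ and $m \geq 1$, some Borel set $E_m \subset \bbR^d$ satisfies
\[
|E_m| \leq (C_1 \sqrt{M})^d\,e^{d m / (2M)} \quad \mbox{and} \quad
\P(S_m \notin E_m) \leq e^{- d (1 + m / M)}.
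\]
\end{lemma}

\begin{proof}
Let $\mu$ and $\Sigma$ be the mean and covariance matrix of $S_1$, and let $Y_m := \Sigma^{-1/2} (S_m - m \mu)$. For each unit vector $u$, the variable $\langle u, Y_1 \rangle$ is log-concave with mean~$0$ and variance~$1$. Such variables have uniformly exponential tails \cite[Chap.~2]{BGVV}, so $\E e^{t \langle u, Y_1 \rangle} \leq e^{C_0 t^2}$ for $|t| \leq 1 / C_0$. We apply this with $t = \sqrt{d / M}$ to the $2^d$ vectors $u = d^{-1/2} (\pm 1, \dots, \pm 1)$. Markov's inequality gives
\[
\P(\|Y_m\|_1 > r) \leq 2^d \exp\big( C_0 d m / M - r / \sqrt{M} \big).
\]
For $r := (C_0 + 2)\,d \sqrt{M}\,(1 + m / M)$ this is at most $e^{- d (1 + m / M)}$. The set of values of $S_m$ for which $\|Y_m\|_1 \leq r$ has volume $(\det \Sigma)^{1/2} (2 r)^d / d!$. Now use~\eqref{slicing}, $d! \geq (d / e)^d$, and $1 + m / M \leq 2 e^{m / (2M)}$.
\end{proof}

\section{An upper bound on $c$}\label{S:upper}

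In this section we set
\[
M := d (\L d)^3, \quad \nu := \frac dM, \quad \ell := d \L(C_1 \sqrt{M}) + d, \quad \omega := \frac{\pi}{\ell + 5 d}.
\]
Then $\ell = \frac d2 (\L d + 3 \L_2 d + O(1))$, and so
\begin{equation}\label{omega}
\omega^2 / 2 = \Delta_d + O(\rho_d).
\end{equation}

\subsection{Exit from a slanted strip}

Let $\widetilde V_m := V_m - \nu m$, and let $\tau$ be the first $m$ for which $\widetilde V_m \notin (-d, \ell)$.

\begin{lemma}\label{L:exit}
There is a number $\kappa = d \omega^2 / 2 - O(1 / M)$ such that $\E e^{\kappa \tau} \leq 3$.
\end{lemma}

\begin{proof}
Let $g(w) := \sin(\omega (w + 3d))$. Let $h$ equal $g$ on $[-2d, \ell + d]$ and equal~$1$ elsewhere. Then $h \geq \sin(\omega d) \geq \omega d / 2$ everywhere. We have
\[
\E e^{i \omega \widetilde V_1} = e^{- i \omega (d + \nu)} (1 - i \omega)^{-d}
= e^{- d \omega^2 / 2}\,[1 + O(\omega \nu + d \omega^3)]
\]
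and $\P(|\widetilde V_1| > d) = e^{- \Omega(d)}$. Hence, for $w \in (-d, \ell)$,
\begin{align*}
\E h(w + \widetilde V_1)
&\leq \E g(w + \widetilde V_1) + 2 \P(|\widetilde V_1| > d) \\
&\leq e^{- d \omega^2 / 2}\,[h(w) + O(\omega \nu + d \omega^3)] \\
&\leq e^{- d \omega^2 / 2}\,[1 + O(\nu / d + \omega^2)]\,h(w).
\end{align*}
Since $\nu / d + \omega^2 = O(1 / M)$, this is at most $e^{- \kappa} h(w)$ for a $\kappa$ of the stated form. So $e^{\kappa (m \wedge \tau)} h(\widetilde V_{m \wedge \tau})$ is a positive supermartingale. By Fatou's lemma, $\E e^{\kappa \tau} \leq \sin(3 \omega d) / \sin(\omega d) \leq 3$.
\end{proof}

\subsection{Counting partly erased chains}

\begin{proposition}[\underline{Upper bound}]\label{P:upper}
We have $c \leq e\,[1 - \Delta_d + O(\rho_d)]$.
\end{proposition}

\begin{proof}
Let $\alpha := 2 / d$ and $\eps := \kappa - \alpha \nu$. Since $1 / (dM) = \rho_d$, \eqref{omega} gives $\eps / d = \Delta_d + O(\rho_d)$. In particular, $0 < \eps < 1 / d$. We will show that
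\begin{equation}\label{summable}
\sum_{k \geq 1} \P\big( H_\lambda(K_\theta(d k)) \geq k \big) < \infty.
\end{equation}
By~\eqref{scaling} this implies $c \leq e^{1 - \eps / d}$, which proves the proposition.

Suppose that $x^1 \prec \dots \prec x^k$ are points of $\Pi \cap K_\theta(dk)$, and let $x^0 := 0$. The piece of this chain from $x^i$ to $x^{i+m}$ has \emph{duration} $m$, \emph{displacement} $z := x^{i+m} - x^i$, and \emph{rise} $u := \theta(z) - d m$. Starting at $x^0$, cut the chain as soon as the current piece has $u - \nu m \notin (-d, \ell)$, and begin a new piece at the cut point. With $E_m$ as in Lemma~\ref{L:cover}, each completed piece has one of three types:
\begin{enumerate}
\item[(1)] $u - \nu m \leq -d$;
\item[(2)] $u - \nu m \geq \ell$ and $z \notin E_m$;
\item[(3)] $u - \nu m \geq \ell$ and $z \in E_m$.
\end{enumerate}
A final unfinished piece, possibly of duration~$0$, is left over. Erase the interior points of every piece of type~(3), retaining its duration and endpoints. Give each piece the weight $e^{- (1 - \alpha) u}$. The rises sum to $\theta(x^k) - dk < 0$, so the product of the weights is at least~$1$.

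The $k$th probability in~\eqref{summable} is therefore at most the expected total weight of all such partly erased chains of total duration $k$. Fix the list of types and durations. On an erased piece we keep only the conditions in~(3), which concern its displacement. The Mecke formula and translation invariance then bound the expected total weight by a product with one factor for each piece. Let $A_1, A_2, A_3$, and $A_0$ be the sums over $m$ of the factors for the three types and for the unfinished piece. The sum in~\eqref{summable} is at most
\[
A_0 \sum_{j \geq 0} (A_1 + A_2 + A_3)^j.
\]

By~\eqref{many}, the factor for an unerased piece of duration $m$ is the expectation of $e^{\alpha V_m + \eps m} = e^{\alpha \widetilde V_m + \kappa m}$ over the event that defines its type. Lemma~\ref{L:exit} gives
\[
A_0 \leq e^{\alpha \ell} \sum_{m \geq 0} e^{\kappa m} \P(\tau > m) < \infty
\quad \mbox{and} \quad
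A_1 \leq e^{- \alpha d} \E e^{\kappa \tau} \leq 3 e^{-2} < \tfrac12.
\]
Next, $\E e^{2 \alpha V_m} = [e^{- 2 \alpha} / (1 - 2 \alpha)]^{dm} \leq e^{16 m / d}$. By the Cauchy--Schwarz inequality and Lemma~\ref{L:cover},
\[
A_2 \leq e^{- d / 2} \sum_{m \geq 1} \exp\Big[ m \Big( \eps + \frac 8d - \frac{\nu}{2} \Big) \Big] = o(1),
\]
because $\nu = (\L d)^{-3}$. Finally, an erased piece contributes just one new point of $\Pi$, so
\[
A_3 \leq \sum_{m \geq 1} \lambda\,|E_m|\,e^{- (1 - \alpha)(\ell + \nu m)}
\leq e^{- d + \alpha \ell} \sum_{m \geq 1} e^{- (\frac12 - \alpha) \nu m} = o(1),
\]
because $\alpha \ell = O(\L d)$. Thus $A_1 + A_2 + A_3 < 1$, and~\eqref{summable} follows.
\end{proof}

\section{A lower bound on $c$}\label{S:lower}

We apply the second-moment method to chains along which $V$ stays in a strip and never crosses it upward too quickly. The first step is to show that the second requirement costs very little.

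\subsection{A lemma about Brownian motion}

\begin{lemma}\label{L:BM}
There is an absolute constant $\eta_0 \in (0, 1)$ with the following property. Suppose that $T \geq 1 / \eta_0$, $J \geq 1$, and $\delta > 0$ satisfy $\delta T \leq \eta_0$ and $\delta J^3 \leq \eta_0$. Put
\[
y(t) := \frac{\delta}{2}\,[J \wedge \L(T / t)], \qquad 0 \leq t \leq T,
\]
with $y(0) = \delta J / 2$. Let $w$ be a standard Brownian motion started at a point of $[\pi / 5, 4 \pi / 5]$. Then, with probability at least $0.29\,e^{- T / 2}$, all of the following hold:
\begin{enumerate}
\item[(i)] $0 < w(t) < \pi - y(t)$ for $0 \leq t \leq T$;
\item[(ii)] $w(t) - w(s) < \pi - y(t - s)$ for $0 \leq s < t \leq T$;
\item[(iii)] $w(T) \in [\pi / 3, 2 \pi / 3]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hP$ be the law of Brownian motion conditioned to remain in $(0, \pi)$, the taboo process of Knight~\cite{Knight}. On paths that stay in $(0, \pi)$ up to time $T$, its density with respect to Wiener measure is $e^{T/2} \sin w(T) / \sin w(0)$. Since $\frac12 \sin(\pi / 5) > 0.29$, it suffices to show that (i)--(iii) hold with $\hP$-probability at least $1/2$.

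Under $\hP$ the generator is $f \mapsto \frac12 f'' + (\cot z) f'$, and the transition density from $x$ to $z$ in time $t$ is
\[
\frac{2 \sin z}{\pi \sin x} \sum_{n \geq 1} e^{- (n^2 - 1) t / 2} \sin(nx) \sin(nz).
\]
Because $|\sin(nx)| \leq n \sin x$, this density is at most $C \sin^2 z$ for $t \geq 1$, and it tends uniformly to $\frac{2}{\pi} \sin^2 z$ as $t \to \infty$. The limit gives mass $\frac13 + \frac{\sqrt3}{2 \pi} > 0.6$ to $[\pi/3, 2\pi/3]$. So (iii) has $\hP$-probability at least $0.6$ if $\eta_0$ is small.

The function $f(z) := 1 + (\pi - z) \cot z$ satisfies $0 \leq f(z) \leq 2 \pi / z$ on $(0, \pi)$ and $f(z) \geq 1 / z$ on $(0, 1]$. The generator maps it to the constant~$1$. Hence $f(w(t)) - t$ is a local martingale. Stopping it when $w$ first enters $(0, y]$ and using Fatou's lemma, we get
\begin{equation}\label{hit}
\hP\Big( \min_{[0, u]} w \leq y \Bigm| w(0) = z \Big) \leq y \Big( \frac{2 \pi}{z} + u \Big), \qquad 0 < y \leq 1.
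\end{equation}
For $u \geq 1$ and $0 < y \leq 1$ this has two consequences.
\begin{enumerate}
\item[(A)] From any starting point $z \leq 4 \pi / 5$, the $\hP$-probability of reaching $\pi - y$ within time $u$ is at most $C y u$. This is~\eqref{hit} reflected about $\pi / 2$.
\item[(B)] From our starting point, the $\hP$-probability of visiting $(0, y]$ during $[a, a + u]$ is at most $C y u$, provided that $a = 0$ or $a \geq 1$. Indeed, the mean of $1 / w(a)$ is then bounded.
\end{enumerate}

For integers $0 \leq j \leq J$, put $u_j := 1 + T e^{-j}$ and $y_j := \delta (j + 1) / 2 \leq 1$. For every $t \in [0, T]$ there is a $j$ with $t \leq u_j$ and $y(t) \leq y_j$, namely $j = \lfloor J \wedge \L(T / t) \rfloor$.

If (i) fails, then for some $j$ the path reaches $\pi - y_j$ by time $u_j$. For a given $j$, (A) bounds the probability of this by $C y_j u_j$.

If (ii) fails, then for some $j$ the path visits $(0, y_j]$ during $[0, T]$ and reaches $\pi - y_j$ at most $u_j$ later. Cover $[0, T]$ by at most $3 T / u_j$ intervals $[i u_j, (i + 1) u_j]$. Apply (B) to each interval, and apply (A) with $u = 2 u_j$ at the first visit to $(0, y_j]$ in that interval. This bounds the probability for a given $j$ by $C (T / u_j)(y_j u_j)^2$.

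Summing over $j$, we find that (i) or (ii) fails with $\hP$-probability at most
\[
C \sum_{0 \leq j \leq J} y_j u_j (1 + T y_j) \leq C (1 + \delta T)(\delta J^3 + \delta T) \leq C \eta_0.
\]
This is less than $0.1$ if $\eta_0$ is small.
\end{proof}

\subsection{Good blocks}\label{S:blocks}

For the rest of the paper we redefine $M$ and $\ell$ slightly:
\[
M := \Big\lfloor \frac{\eta_0}{300}\,d (\L d)^3 \Big\rfloor, \qquad
\ell := \frac d2 \L M - d.
\]
We also set
\[
m_0 := \Big\lfloor \frac{d}{(\L d)^2} \Big\rfloor, \quad
T := \frac{\pi^2 d M}{(\ell - 2d)^2}, \quad
\Lambda := 4 e^{T/2}, \quad
\eps := \frac{\L \Lambda}{M}.
\]
Again $\ell = \frac d2 (\L d + 3 \L_2 d + O(1))$. Thus $T$ has order $\L d$, so $\Lambda = d^{O(1)}$, and
\begin{equation}\label{eps}
\frac{\eps}{d} = \frac{\pi^2}{2 (\ell - 2d)^2} + \frac{\L 4}{d M} = \Delta_d + O(\rho_d).
\end{equation}
For $0 \leq m \leq M$ let $Y(m) := \frac d2 \L(M / \max\{m, m_0\})$, a nonincreasing function of $m$.

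\begin{definition}
A real sequence $(v_0, \dots, v_M)$ is \emph{good} if
\begin{enumerate}
\item[(G1)] $0 < v_j < \ell - Y(j)$ for all $j$, and $v_M \in [\ell / 4, 3 \ell / 4]$;
\item[(G2)] $v_j - v_i < \ell - Y(j - i)$ for all $i < j$;
\item[(G3)] $|v_j - v_i| \leq d / 40$ whenever $|j - i| \leq m_0$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{L:good}
For each $v_0 \in [\ell / 4, 3 \ell / 4]$, the sequence $(v_0 + V_j)_{0 \leq j \leq M}$ is good with probability at least $1 / \Lambda$.
\end{lemma}

\begin{proof}
We may regard $V_j$ as the sum of the first $dj$ terms of a sequence of independent centered Exponential$(1)$ variables. By the theorem of Koml\'os, Major, and Tusn\'ady~\cite{KMT}, the first $N$ partial sums of that sequence can be coupled with a standard Brownian motion $B$ so that the largest discrepancy exceeds $C \L N + x$ with probability at most $C e^{- x / C}$. Hence $|V_j - B(dj)| \leq d$ for all $j \leq M$, except with probability $e^{- \Omega(d)}$.

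Write $\ell' := \ell - 2d$, and apply Lemma~\ref{L:BM} with
\[
w(t) := \frac{\pi}{\ell'} \big[ v_0 - d + B(\ell'^2 t / \pi^2) \big], \quad
\delta := \frac{\pi d}{\ell'}, \quad J := \L(M / m_0).
\]
The hypotheses hold because $T \to \infty$, $\delta T \to 8 \pi^3 \eta_0 / 300 < \eta_0$, and $\delta J^3 \to 0$. Step $j$ corresponds to time $t = j T / M$, at which $y(t) = \pi Y(j) / \ell'$. So (i)--(iii) imply
\begin{gather*}
d < v_0 + B(dj) < \ell - d - Y(j), \qquad v_0 + B(dM) \in [\ell / 3, 2 \ell / 3], \\
B(dj) - B(di) < \ell - 2d - Y(j - i) \quad \mbox{for $i < j$}.
\end{gather*}
When the coupling succeeds, these give (G1) and (G2).

By Bernstein's inequality and a union bound, (G3) fails with probability at most $2 M m_0\,e^{- \Omega(d / m_0)} = e^{- \Omega((\L d)^2)}$. Both exceptional probabilities are $o(e^{- T / 2})$, and the lemma follows.
\end{proof}

Let $k := d^9 M$, so that $d^{10} \leq k \leq d^{11}$. Divide the steps $1, \dots, k$ into consecutive \emph{blocks} of $M$ steps. We define a law $Q$ for $(S_1, \dots, S_k)$ one block at a time, and we call $\ell / 2 + V_j$ the \emph{level} at time $j$. If the level at the start of a block lies in $[\ell / 4, 3 \ell / 4]$, the steps of that block are independent with density $p$, conditioned on the levels of the block forming a good sequence. Otherwise the steps are left unconditioned. The second case never arises under $Q$.

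For a set $F$ of blocks, let $Q^F$ be defined in the same way, but with the conditioning omitted in the blocks of $F$. Lemma~\ref{L:good} shows that
\begin{equation}\label{free}
Q \leq \Lambda^{\# F}\,Q^F
\end{equation}
as measures.

Under $Q$ we have almost surely, for all $0 \leq i < i + m \leq k$,
\begin{gather}
|V_{i+m} - V_i| < \ell, \qquad |V_{i+m} - V_i| \leq d / 20 \ \mbox{ if $m \leq m_0$}, \label{twosided} \\
V_{i+m} - V_i \leq U(m) :=
\begin{cases}
d / 20 & \mbox{if $m \leq m_0$}, \\
\frac d2 \L(m \wedge M) - d & \mbox{if $m > m_0$}.
\end{cases} \label{U}
\end{gather}
Only the case $m_0 < m < M$ of~\eqref{U} needs comment. There $U(m) = \ell - Y(m)$. If the window lies within one block, (G2) applies. Otherwise the window ends at some position $j \leq m$ of a block. By (G1), its final level is less than $\ell - Y(j) \leq \ell - Y(m)$, and its initial level is positive.

\subsection{The second moment}

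Let $q$ be the density of $Q$, and define
\begin{equation}\label{Z}
Z := \lambda^{-k} \sum_{\substack{x^1, \dots, x^k \in \Pi \\ 0 \prec x^1 \prec \dots \prec x^k}} q(x^1, \dots, x^k).
\end{equation}
By the Mecke formula, $\E Z = 1$.

\begin{lemma}\label{L:second}
We have $\E Z^2 \leq e^{2 \ell}$.
\end{lemma}

\begin{proof}
The common points of two chains occur in the same order in both. Suppose that there are $r$ of them, with indices $I = (i_1 < \dots < i_r)$ in the first chain and $I' = (i'_1 < \dots < i'_r)$ in the second. Put $i_0 := i'_0 := 0$. Let $q_I(z_1, \dots, z_r)$ be the joint density under $Q$ of the increments $S_{i_s} - S_{i_{s-1}}$, $1 \leq s \leq r$. The Mecke formula gives
\begin{equation}\label{expand}
\E Z^2 = \sum_{I, I'} \lambda^{-r} \int q_I(z)\,q_{I'}(z)\,dz,
\end{equation}
where the term with $r = 0$ equals~$1$.

Fix a pair $(I, I')$ whose term is nonzero. Write
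\[
a_s := i_s - i_{s-1}, \qquad b_s := i'_s - i'_{s-1}, \qquad u_s := \theta(z_s) - d b_s.
\]
Call $s$ a \emph{common step} if $a_s = b_s = 1$, and a \emph{loop} otherwise. Let $\beta$ be the number of loops. The $r - \beta$ common steps form $\beta + 1$ runs, some possibly empty.

\smallskip
\emph{Step 1: constraints.} By~\eqref{twosided}--\eqref{U}, almost everywhere on $\{q_I q_{I'} > 0\}$ we have $u_s \leq U(b_s)$ and $\sum_s u_s \geq - \ell$. Hence
\begin{equation}\label{telescope}
\prod_{s\ \mathrm{common}} e^{- u_s} \leq e^{\ell} \prod_{s\ \mathrm{loop}} e^{U(b_s)}.
\end{equation}
Applying~\eqref{twosided} to both chains shows that $|a_s - b_s| < 2 \ell / d = O(\L d)$, and that $a_s = b_s$ if both are at most $m_0$. It follows that every loop satisfies
\begin{equation}\label{ab}
a_s \wedge b_s \geq \max\{2, b_s / 2\}.
\end{equation}

\smallskip
\emph{Step 2: removing the conditioning.} Let $F$ be the set of blocks that meet $(i_s - M, i_s]$ for some loop $s$. Let $F'$ be the set of blocks that either meet $(i'_s - M, i'_s]$ for some loop $s$ or contain the step $i'_s$ for some common step $s$. A run of $j$ consecutive steps meets at most $j / M + 2$ blocks. Therefore
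\[
\# F \leq 2 \beta \quad \mbox{and} \quad \# F' \leq 2 \beta + \frac{r - \beta}{M} + 2 (\beta + 1).
\]
Let $f_s = f_s(z_s \mid z_1, \dots, z_{s-1})$ be the conditional density, under $Q^F$, of the $s$th increment along $I$ given the earlier ones. Define $g_s$ in the same way from $Q^{F'}$ and $I'$. Since $\Lambda^{1/M} = e^{\eps}$, \eqref{free} gives
\[
q_I\,q_{I'} \leq \Lambda^{6 \beta + 2}\,e^{\eps (r - \beta)} \prod_{s = 1}^r f_s\,g_s.
\]
For a common step, $g_s = p(z_s)$, and so $\lambda^{-1} e^{\eps} g_s \leq e^{- u_s}$. For a loop we use $\lambda^{-1} \leq e^d$. With~\eqref{telescope}, this shows that the $(I, I')$ term in~\eqref{expand} is at most
\begin{equation}\label{term}
\Lambda^{6 \beta + 2}\,e^{\ell} \int \prod_{s\ \mathrm{common}} f_s \prod_{s\ \mathrm{loop}} \big( e^{d + U(b_s)} f_s\,g_s \big)\,dz.
\end{equation}

\smallskip
\emph{Step 3: each loop is exponentially costly.} Integrate in~\eqref{term} over $z_r, \dots, z_1$, in that order. A common step contributes the factor~$1$.

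Consider a loop $s$. Under $Q^F$, the last $a_s \wedge M$ steps of the $s$th increment have density $p$ and are independent of each other and of all earlier steps. So $f_s$ is a mixture of translates of $p_{a_s \wedge M}$, and $\|f_s\|_2 \leq \|p_{a_s \wedge M}\|_2$ whatever the values of $z_1, \dots, z_{s-1}$. Likewise $\|g_s\|_2 \leq \|p_{b_s \wedge M}\|_2$. By the Cauchy--Schwarz inequality, \eqref{ab}, and Lemma~\ref{L:spread}, the loop contributes at most
\[
e^{U(b_s)} \left( \frac{8}{5\,(a_s \wedge b_s \wedge M)} \right)^{d/2}
\leq
\begin{cases}
e^{d/20}\,(4/5)^{d/2} & \mbox{if $b_s \leq m_0$}, \\
e^{-d}\,(16/5)^{d/2} & \mbox{if $b_s > m_0$}.
\end{cases}
\]
Both bounds are less than $e^{- d / 20}$.

\smallskip
\emph{Step 4: summation.} A pair $(I, I')$ with $\beta$ loops is determined by the lengths of its $\beta + 1$ runs and the $\beta$ pairs $(a_s, b_s)$. So there are at most $(k + 1)^{3 \beta + 1}$ such pairs, and
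\[
\E Z^2 \leq (k + 1)\,\Lambda^2 e^{\ell} \sum_{\beta \geq 0} \big[ (k + 1)^3 \Lambda^6 e^{- d / 20} \big]^{\beta}.
\]
Since $k$ and $\Lambda$ are $d^{O(1)}$, this is at most $e^{2 \ell}$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:cone}}

\begin{proposition}[\underline{Lower bound}]\label{P:lower}
We have $c \geq e\,[1 - \Delta_d - O(\rho_d)]$.
\end{proposition}

\begin{proof}
Let $H := H_\lambda(K_\theta(dk + \ell))$. By~\eqref{twosided}, $Z > 0$ implies $H \geq k$ almost surely. Hence, by Lemma~\ref{L:second},
\[
\P(H \geq k) \geq \frac{(\E Z)^2}{\E Z^2} \geq e^{- 2 \ell} \geq e^{- d^2}.
\]
If $\E H < k$, then~\eqref{conc} bounds the same probability above by $\exp[- (k - \E H)^2 / (2k)]$. In either case, because $k \geq d^{10}$,
\begin{equation}\label{EH}
\E H \geq k - d \sqrt{2k} \geq (1 - 2 d^{-4})\,k.
\end{equation}
On the other hand, \eqref{scaling} gives $\E H \leq c\,e^{-1 + \eps / d} (k + \ell / d)$. Thus $c \geq e^{1 - \eps / d} [1 - O(d^{-4})]$, and~\eqref{eps} completes the proof.
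\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:cone} and Theorem~\ref{T:main}{\rm (a)}]
Propositions~\ref{P:upper} and~\ref{P:lower} give~\eqref{goal}, with constants that depend on neither $K$ nor $\theta$. This is Theorem~\ref{T:cone}(a). Part~(b) follows from~\eqref{dual}, since $\theta(x)\,|K_\theta(1)|^{1/d} = |K_\theta(\theta(x))|^{1/d}$. As noted in Section~\ref{S:main}, Theorem~\ref{T:main}(a) is the case of the orthant.
\end{proof}

\section{Growing dimension}\label{S:growing}

The lower bound used chains whose length is only polynomial in $d$. This allows the dimension to grow with the sample size.

\begin{proof}[Proof of Theorem~\ref{T:main}{\rm (b)}]
Take $K = (0, \infty)^d$ and $\theta(x) = x_+$, and keep the parameters of Section~\ref{S:blocks}. Let $h(s) := \E H((0, s)^d)$. This function is nondecreasing and superadditive, and $h(s) \leq c_d s$ by Lemma~\ref{L:dual}.

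The conditioning in $Q$ involves only the coordinate sums $\sigma_1, \dots, \sigma_k$ of the steps. Given these sums, the steps are therefore independent, and the $i$th is uniform on the simplex $\{x \in K: x_+ = \sigma_i\}$. Each of its coordinates has mean $\sigma_i / d$ and variance at most $(\sigma_i / d)^2$, which is at most~$2$ by (G3). By Chebyshev's inequality and a union bound over the coordinates,
\[
Q\big( S_k \in (0, k')^d \big) \geq \tfrac12, \qquad \mbox{where } k' := k + \ell / d + 2 \sqrt{k d} = [1 + O(d^{-4})]\,k.
\]

Restrict the sum~\eqref{Z} to chains ending in $(0, k')^d$. The restricted sum has mean at least $1/2$ and second moment at most $e^{2 \ell}$, so it is positive with probability at least $\frac14 e^{- 2 \ell} \geq e^{- d^2}$. Thus~\eqref{EH} holds also for $H = H_\lambda((0, k')^d)$. With $s_0 := \lambda^{1/d} k' \leq d^{11}$, this says that
\[
h(s_0) \geq e^{1 - \eps / d}\,[1 - O(d^{-4})]\,s_0.
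\]
We have $h(s) \geq \lfloor s / s_0 \rfloor h(s_0)$. Combining this with~\eqref{eps} and Theorem~\ref{T:main}(a), we obtain
\[
h(s) = e\,s\,[1 - \Delta_d + O(\rho_d)] \quad \mbox{uniformly for $s \geq d^{15} / 2$}.
\]
For such $s$, \eqref{conc} shows that $|H((0, s)^d) - h(s)| \leq d^{-4} s$ with probability tending to~$1$ as $d \to \infty$.

It remains to fix the sample size. After a monotone change of coordinates, the observations are uniform on the unit cube. Let $s_\pm := (n \pm n^{2/3})^{1/d}$, and let $N_\pm$ be Poisson variables with means $s_\pm^d$, independent of the observations. Then $H_{N_\pm}$ has the law of $H((0, s_\pm)^d)$, and $H_{N_-} \leq H_n \leq H_{N_+}$ with probability tending to~$1$. Since $s_\pm = [1 + O(d^{-4})]\,n^{1/d}$ and $n^{1/d} \geq d^{15}$, the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Beckner}
W.~Beckner. Inequalities in Fourier analysis. \emph{Ann. of Math.}, 102:159--182, 1975.

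\bibitem{BeG}
J.~B\'erard and J.-B.~Gou\'er\'e. Brunet--Derrida behavior of branching-selection particle systems on the line. \emph{Comm. Math. Phys.}, 298:323--342, 2010.

\bibitem{BIJM}
C.~Bhattacharjee, A.~Ilienko, B.~Jin, and I.~Molchanov. From Gaussian to stable and back: Non-Pareto points in growing dimension. arXiv:2611.01096, 2026.

\bibitem{BBbox}
B.~Bollob\'as and G.~Brightwell. Box-spaces and random partial orders. \emph{Trans. Amer. Math. Soc.}, 324:59--72, 1991.

\bibitem{BBhigh}
B.~Bollob\'as and G.~Brightwell. Random high-dimensional orders. \emph{Adv. in Appl. Probab.}, 27:161--184, 1995.

\bibitem{BW}
B.~Bollob\'as and P.~Winkler. The longest chain among random points in Euclidean space. \emph{Proc. Amer. Math. Soc.}, 103:347--353, 1988.

\bibitem{BLM}
S.~Boucheron, G.~Lugosi, and P.~Massart. A sharp concentration inequality with applications. \emph{Random Structures Algorithms}, 16:277--292, 2000.

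\bibitem{BGVV}
S.~Brazitikos, A.~Giannopoulos, P.~Valettas, and B.-H.~Vritsiou. \emph{Geometry of Isotropic Convex Bodies}. American Mathematical Society, 2014.

\bibitem{BG}
G.~Brightwell and R.~Gregory. Structure of random discrete spacetime. \emph{Phys. Rev. Lett.}, 66:260--263, 1991.

\bibitem{BD}
\'E.~Brunet and B.~Derrida. Shift in the velocity of a front due to a cutoff. \emph{Phys. Rev. E}, 56:2597--2604, 1997.

\bibitem{CEH}
J.~Calder, S.~Esedo\=glu, and A.~O.~Hero. A Hamilton--Jacobi equation for the continuum limit of nondominated sorting. \emph{SIAM J. Math. Anal.}, 46:603--638, 2014.

\bibitem{CV}
F.~Comets and V.~Vargas. Majorizing multiplicative cascades for directed polymers in random media. \emph{ALEA}, 2:267--277, 2006.

\bibitem{CoD}
J.~Cook and B.~Derrida. Directed polymers in a random medium: $1/d$ expansion and the $n$-tree approximation. \emph{J. Phys. A}, 23:1523--1554, 1990.

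\bibitem{CD}
J.~T.~Cox and R.~Durrett. Oriented percolation in dimensions $d \geq 4$: bounds and asymptotic formulas. \emph{Math. Proc. Cambridge Philos. Soc.}, 93:151--162, 1983.

\bibitem{Fill}
J.~A.~Fill. A new fine-scale Berry--Esseen-type Gumbel-limit theorem for multivariate maxima. arXiv:2601.18170, 2026.

\bibitem{FN}
J.~A.~Fill and D.~Q.~Naiman. The Pareto record frontier. \emph{Electron. J. Probab.}, 25:Paper No.~92, 2020.

\bibitem{FNS}
J.~A.~Fill, D.~Q.~Naiman, and A.~Sun. Sharpened localization of the trailing point of the Pareto record frontier. arXiv:2402.17221, 2024.

\bibitem{GHS}
N.~Gantert, Y.~Hu, and Z.~Shi. Asymptotics for the survival probability in a killed branching random walk. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 47:111--129, 2011.

\bibitem{Ham}
J.~M.~Hammersley. A few seedlings of research. In \emph{Proc. Sixth Berkeley Symp. Math. Statist. Probab.}, vol.~1, pages 345--394, 1972.

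\bibitem{KL}
B.~Klartag and J.~Lehec. Affirmative resolution of Bourgain's slicing problem using Guan's bound. \emph{Geom. Funct. Anal.}, 35, 2025. arXiv:2412.15044.

\bibitem{Knight}
F.~B.~Knight. Brownian local times and taboo processes. \emph{Trans. Amer. Math. Soc.}, 143:173--185, 1969.

\bibitem{KMT}
J.~Koml\'os, P.~Major, and G.~Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF.~II. \emph{Z. Wahrsch. Verw. Gebiete}, 34:33--58, 1976.

\bibitem{LP}
G.~Last and M.~Penrose. \emph{Lectures on the Poisson Process}. Cambridge University Press, 2018.

\bibitem{LS}
B.~F.~Logan and L.~A.~Shepp. A variational problem for random Young tableaux. \emph{Adv. Math.}, 26:206--222, 1977.

\bibitem{MR}
B.~Mallein and S.~Ramassamy. Barak--Erd\H{o}s graphs and the infinite-bin model. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 57:1940--1967, 2021.

\bibitem{Pittel}
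B.~Pittel. On increasing sequences formed by points from a random finite subset of a hypercube. arXiv:2505.05365, 2025.

\bibitem{Steele}
J.~M.~Steele. Limit properties of random variables associated with a partial ordering of $R^d$. \emph{Ann. Probab.}, 5:395--403, 1977.

\bibitem{VK}
A.~M.~Vershik and S.~V.~Kerov. Asymptotics of the Plancherel measure of the symmetric group and the limiting form of Young tableaux. \emph{Soviet Math. Dokl.}, 18:527--531, 1977.

\bibitem{Winkler}
P.~Winkler. Random orders. \emph{Order}, 1:317--331, 1985.

\end{thebibliography}

\end{document}
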